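\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[1]

\title{On integers of the form $p_1p_2+2^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R(n)$ be the number of positive integers $k$ for which $n-2^k$ is a
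product of two primes. Call $n$ covered if some finite set of primes contains
a divisor of $n-2^k$ for every $k$. We prove that $R(n)\to\infty$ along almost
all integers which are not covered, and we give an asymptotic formula for
$R(n)$ in mean. In particular, up to a set of density zero, the covering
congruences of Erd\H{o}s are the only obstruction to writing an integer as
$p_1p_2+2^k$. The proof uses the recently established zero-free half-plane for
Dirichlet $L$-functions.
\end{abstract}

\section{Introduction}
We write $\N$ for the positive integers and reserve the letter $p$, with or
without indices, for primes. A statement holds for \emph{almost all} members of
a set if the exceptions have asymptotic density zero in $\N$.

The problem of writing an odd number as $p+2^k$ was raised by de
Polignac~\cite{Polignac} in 1849. Romanoff~\cite{Romanoff} showed in 1934 that
a positive proportion of the integers can be so written. In 1950,
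Erd\H{o}s~\cite{Erdos50} found an obstruction. Call $n$ \emph{covered} if there
is a finite set of primes which contains a divisor of $n-2^k$ for every
$k\in\N$. Even numbers are covered, and Erd\H{o}s used a covering system to
construct an infinite progression of covered odd numbers. As the mean number of
representations $n=p+2^k$ is bounded, one expects further exceptions. The
density of the representable integers is conjectured to be about $0.437$
\cite{DDDR}. Recently Yan~\cite{Yan}, settling a conjecture of Chen, showed for
this problem and its variants with several sparse powers of $2$ that any fixed
number of representations is exceeded on a set of positive lower density.

The nearest approximation to de Polignac's problem replaces $p$ by a product of
two primes. Chen~\cite{Chen} showed in 2000 that the obstruction survives: a
positive proportion of the odd numbers are not of the form
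$2^k\pm p_1^{a}p_2^{b}$. In the other direction, Li and Pan~\cite{LiPan} showed
that sums of $2^k$ and a number with at most two prime factors have positive
lower density even when $k$ is prime; see also \cite{DingLiLi}. Such results
rest on upper bound sieves, which lose a constant factor. Erd\H{o}s asked
whether density $1-\eps$ is reached when the number of prime factors may depend
on $\eps$, and a sieve argument answered this affirmatively in 2026; see
\cite{Bloom}.

For $n\in\N$, let
\[
 R(n)=|\{k\in\N:\ n-2^k\text{ is a product of two primes}\}|.
\]
For $w\ge2$ and $W=\prod_{p\le w}p$, let
\[
 \Sg_w(n)=\frac{W}{\varphi(W)}\lim_{M\to\infty}
 \frac{|\{1\le k\le M:\gcd(n-2^k,W)=1\}|}{M}.
\]
This function has period $W$, and $n$ is covered exactly when $\Sg_w(n)=0$ for
some $w$. As $w\to\infty$, the density of $\{n:\Sg_w(n)>0\}$ decreases to a
limit $\Delta$. Our main results show that two prime factors suffice and that
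there is no other obstruction.

\begin{theorem}\label{thm:main}
Almost all positive integers which are not covered are of the form
$p_1p_2+2^k$. More precisely, let $\psi(n)\to\infty$ and
$\psi(n)=o(\log\log n)$. Then $R(n)\ge\psi(n)$ for almost all $n$ which are not
covered. The set $\{n:R(n)\ge\psi(n)\}$ has asymptotic density $\Delta$, and
$0.39<\Delta<1/2$.
\end{theorem}

\begin{theorem}\label{thm:asym}
We have
\[
 \lim_{w\to\infty}\limsup_{x\to\infty}\frac1x\sum_{n\le x}
 \left|\frac{R(n)\log2}{\log\log x}-\Sg_w(n)\right|=0.
\]
\end{theorem}

\begin{corollary}\label{cor}
An infinite arithmetic progression contains no covered integer if and only if,
for every $t\in\N$, almost all of its terms satisfy $R(n)\ge t$.
\end{corollary}

The number of prime factors is optimal, since with one prime the number of
representations tends to infinity only on sets of density zero. We make no
claim about the density of the integers $p+2^k$. One of our inputs,
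Lemma~\ref{lem:qrh}, is taken from the 2026 preprints \cite{QRH}. It is applied
only in Lemma~\ref{lem:orbit} and on the major arcs, and any fixed zero-free
half-plane would serve after a change of constants.

As in work on the Linnik--Goldbach problem \cite{Gallagher}, we divide the
circle according to the size of the exponential sum over the powers of $2$.
Where this sum is large we exploit the smaller prime factor, using ideas of
Daboussi and K\'atai~\cite{Katai} and of Matom\"aki and
Radziwi\l\l~\cite{MR}; compare Ter\"av\"ainen~\cite{Ter}. The main difficulty
is the region where the sum is small, because with a single power of $2$
Parseval's identity leaves only a factor $\log\log x$ to spare. Here the new
tool is the sieve inequality of Lemma~\ref{lem:key}. Its proof adapts the
Kikuchi matrices of Wein, El Alaoui and Moore~\cite{WAM}, and is related in
spirit to the densification of Conlon, Fox and Zhao~\cite{CFZ}. Small primes
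are treated by a variant of Montgomery's inequality for sifted sets
\cite[Chapter~3]{Mont}.

\section{Preliminary lemmas}

Let $X$ be large, let $\T=\mathbb R/\Z$ and $e(\alpha)=e^{2\pi i\alpha}$, and put
\[
 L=\log X,\qquad \ell=\log L,\qquad
 m=\lfloor\log(X/L^2)/\log2\rfloor .
\]
The symbol $\E$ denotes an average, and exponents $a,a_i,b_i$ run over
$[m]=\{1,\ldots,m\}$. For $h:\Z\to\mathbb C$, $E\subseteq\T$ and
$v:[m]\to\mathbb C$, let
\[
 \widehat h(\alpha)=\sum_nh(n)e(n\alpha),\qquad
 I(h;E)=\int_E|\widehat h|^2,\qquad
 G_v(\alpha)=\E_a\,v(a)e(2^a\alpha).
\]
We put $\|h\|^2=\sum|h(n)|^2$ and write $G$ for $G_v$ with $v=1$. Let $\rho(d)$
be the order of $2$ modulo the odd part of $d$, let $\omega(d)$ be the number of
prime divisors of $d$, and let $c_d(n)$ be the Ramanujan sum.

\begin{lemma}[\cite{QRH}]\label{lem:qrh}
No Dirichlet $L$-function vanishes in $\Re s>11/12$.
\end{lemma}

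By the explicit formula it follows that, for $\chi$ modulo $q$, real $t$ and
$2\le P<P'\le2P$,
\begin{equation}\label{eq:qrh}
 \sum_{P<p\le P'}\chi(p)p^{-it}
 =\one_{\chi=\chi_0}\int_P^{P'}\frac{x^{-it}}{\log x}\,dx
 +O\bigl(P^{19/20}\log^2(q(|t|+2))\bigr).
\end{equation}

\begin{lemma}[{\cite[Theorem~4.2]{PMT}}]\label{lem:ES}
Let $H$ be a bounded Hermitian matrix depending on a finite family $Z=(Z_i)$ of
independent random variables. Let $H^{(i)}$ be obtained by replacing $Z_i$ with
an independent copy, and let $V=\frac12\sum_i\E[(H-H^{(i)})^2\mid Z]$. Then
$\E\tr(H-\E H)^{2k}\le(4k)^k\,\E\tr V^k$ for all $k\in\N$.
\end{lemma}

\begin{lemma}[\cite{Bourgain}]\label{lem:B}
For every $\delta>0$ there is $c>0$ with the following property. If $q$ is
large, $\Gamma$ is a subgroup of $(\Z/q\Z)^*$ with $|\Gamma|\ge q^\delta$, and
$\gcd(b,q)=1$, then $|\E_{x\in\Gamma}e(bx/q)|\le q^{-c}$.
\end{lemma}

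\begin{lemma}[\cite{Erdos71}]\label{lem:E}
For $N\ge3$ we have $\prod_{p\mid2^N-1}(1-1/p)^{-1}\ll\log\log N$.
\end{lemma}

Taking $N=t!$, we see that the sum of $4^{\omega(d)}d/\varphi(d)^2$ over the
$d$ with $4\nmid d$ and $\rho(d)\le t$ is $O(\log^4(2t))$. Hence
\begin{equation}\label{eq:conv}
 \sum_{4\nmid d}\frac{4^{\omega(d)}d}{\varphi(d)^2\rho(d)}<\infty.
\end{equation}

\begin{lemma}\label{lem:count}
For any $b$, the equation $2^{a_1}+\cdots+2^{a_j}=b$ has at most $4^jj!$
solutions.
\end{lemma}

\begin{proof}
Merging two equal terms as long as possible leads to the binary expansion of
$b$. So the multiset $\{a_i\}$ is determined by a forest of full binary trees
with $j$ leaves, one tree for each nonzero digit of $b$. Marking the leaves in
preorder encodes the forest by a binary word of a fixed length less than $2j$.
\end{proof}

\begin{lemma}\label{lem:key}
Let $j\in\N$, and let $\mathcal S\subset\T$ have $D$ elements. Let $\mathcal V$
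be a set of at most $2^j$ functions $v(a)=\sum_{s\in\mathcal S}c_se(2^as)$, each
with $|c_s|\le1$ and $\E_a|v(a)|^2=1$. Suppose that
\begin{equation}\label{eq:hyp}
 A\ge\ell^{1/2},\quad j\ge100\ell\log A,\quad
 10^3j\sqrt A\le K\le m,\quad m/A\ge D^2j^4\sqrt{m/K}.
\end{equation}
Put $Y=\exp(jA/\log^3A)$. Let $h$ be the indicator function of a set of
integers in $(X,2X]$ whose prime factors in $(m^{3j},Y]$, if any, all lie in
one interval $(U,U^2]$. Then, uniformly,
\[
 I\Bigl(h;\bigl\{\max_{v\in\mathcal V}|G_v|^2\ge K/m\bigr\}\Bigr)
 \ll\frac{\ell\log^3A}{A}\|h\|^2+XL^{-10}.
\]
\end{lemma}

\begin{proof}
Put $\eta=\sqrt{K/m}$ and $r=\lceil m/A\rceil$, so that $j^4\le r\le2m/A$. Let
$\mathcal Q$ consist of the primes in $(m^{3j},Y]\setminus(U,U^2]$ which divide
no nonzero number $\sum_{i\le j}(2^{a_i}-2^{b_i})$. The last condition removes
at most $2m^{2j+1}$ primes. Therefore
\[
 \Sigma:=\sum_{p\in\mathcal Q}\frac1p\le\log A,\qquad
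 \frac1{2A}\le\theta:=\prod_{p\in\mathcal Q}\Bigl(1-\frac1p\Bigr)
 \ll\frac{\ell\log^3A}{A}.
\]
Let $t=2\lceil5\log A\rceil$. Let $\nu(n)$ be the sum of $\mu(d)$ over the
divisors $d$ of $n$ which are products of at most $t$ primes of $\mathcal Q$,
and let $\omega_{\mathcal Q}(n)$ count the primes of $\mathcal Q$ dividing $n$.
Then $\nu=1$ where $\omega_{\mathcal Q}=0$, and
$\nu=\binom{\omega_{\mathcal Q}-1}{t}\ge0$ elsewhere. In particular $\nu\ge h$,
and the mean of $\nu$ is at most $\theta+\Sigma^{t+1}/(t+1)!\le2\theta$. Let
$\theta^*\le2\theta$ be the mean of $\nu^*=\nu\one_{\omega_{\mathcal Q}\le L}$,
and note that $\nu^*\le L^t$.

\medskip\noindent\emph{Step 1: a matrix estimate.}
Consider functions of $(\ba,\bb)\in[m]^r\times[m]^r$, with the inner product
given by averaging, and put
\[
 u=u(\ba,\bb)=\sum_{i\le r}(2^{a_i}+2^{b_i})\le X/L.
\]
For a set $S$ of $j$ coordinates, all in $\ba$ or all in $\bb$, let $\pi_S$ be
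the projection which averages over these coordinates. Let $\mathcal H$ be the
space of functions in the range of $\sum_S\pi_S$ which are symmetric in the
$a_i$ and symmetric in the $b_i$. Let $\Pi$ be the orthogonal projection onto
$\mathcal H$. As the $\pi_S$ commute, we have $\Pi\le\sum_S\pi_S$. Also
\[
 \dim\mathcal H\le\binom{m+r}{r}^2\le A^{3r}.
\]
We regard functions of $u$ as multiplication operators. If $p\in\mathcal Q$ and
$\one_C$ is the indicator of a residue class of $u$ modulo $p$, then
$\|\pi_S\one_C\pi_S\|\le4^jj!/m^j$ by Lemma~\ref{lem:count} and the choice of
$\mathcal Q$. Thus
\begin{equation}\label{eq:class}
 \|\Pi\one_C\Pi\|=\|\one_C\Pi\one_C\|
 \le2\binom rj\frac{4^jj!}{m^j}\le2(8/A)^j.
\end{equation}
Put $H(y)=\Pi(\nu(y+u)-\theta^*)\Pi$ and $\tau=(128/A)^{j/2}$. We claim that
\begin{equation}\label{eq:good}
 |\{1\le y\le3X:\|H(y)\|>\tau\}|\ll Xe^{-r}.
\end{equation}

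First let $y$ be uniform modulo $\prod_{p\in\mathcal Q}p$, and define $H^*$ like
$H$ with $\nu^*$ in place of $\nu$, so that $\E H^*=0$. Resampling $y$ modulo
$p$ changes $\nu^*(y+u)$ by a function $\xi_p$ with $|\xi_p|\le L^t$, supported
on two classes modulo $p$. By \eqref{eq:class},
\[
 (\Pi\xi_p\Pi)^2\le4(8/A)^j\,\Pi\xi_p^2\Pi .
\]
At a given point, $\xi_p=0$ unless $\omega_{\mathcal Q}(y+u)\le L+1$. If
$p\nmid y+u$, then $\xi_p\ne0$ with conditional probability at most $1/p$. So
$\sum_p\E[\xi_p^2\mid y]\le2L^{2t+1}$ everywhere, and
$\|V\|\le4(8/A)^jL^{2t+1}$ in Lemma~\ref{lem:ES}. Take
$k=\lceil3r(\log A)/j\rceil$. Then $16kL^{2t+1}\le2^j$ by \eqref{eq:hyp}, and so
\[
 \E\tr(H^*)^{2k}\le A^{3r}(16/A)^{jk}=A^{3r}8^{-jk}\tau^{2k}\le A^{-3r}\tau^{2k}.
\]
Since $jk\le4r\log A$ and $A\to\infty$, the numbers $A^{3r}$, $\tau^{-2k}$ and
$Y^{kt}$ are all $X^{o(1)}$. On expanding $\nu$, we find that $\tr H(y)^{2k}$ is
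a sum of $X^{o(1)}$ periodic functions of $y$, each of size and period at most
$X^{o(1)}$. Moreover $H=H^*$ outside an event of probability at most
$X\Sigma^{\lceil L\rceil}/\lceil L\rceil!\le X^{-2}$. Consequently
\[
 \sum_{1\le y\le3X}\tr H(y)^{2k}\ll XA^{-3r}\tau^{2k}+X^{o(1)},
\]
which gives \eqref{eq:good}.

\medskip\noindent\emph{Step 2: a test function.}
Let $\mathcal M=\sum_{v\in\mathcal V}|G_v/\eta|^{2j}$. This is a polynomial in
the real and imaginary parts of the $D$ numbers $G(\alpha+s)$,
$s\in\mathcal S$. Put $\delta=\eta/(200jD)\ge1/m$, and allow these $2D$ real
variables to acquire imaginary parts of size at most $\delta$. The linear forms
representing $G_v$ and $\overline{G_v}$ then change by at most $\eta/(100j)$. A
term of $\mathcal M$ with $|G_v|\ge\eta/4$ keeps a positive real part, and any
other term has modulus at most $9^{-j}$. Hence $(1+\mathcal M)^{-1}$ is
holomorphic and bounded by $2$ in this tube.

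It follows that its Chebyshev coefficients on $[-1,1]^{2D}$ of total degree $d$
are at most $2\cdot4^De^{-\delta d/2}$ in modulus. Truncate the expansion at
total degree $d_0=\lceil Dj^2/\delta\rceil$, which is $o(r)$ by \eqref{eq:hyp}.
The error is at most $2(16/\delta)^{2D}e^{-Dj^2/4}\le m^{-3j}$, whereas
$1+\mathcal M\le m^{2j}$ on $\T$. We obtain a real trigonometric polynomial
$\Omega$ with
\[
 1/2\le(1+\mathcal M)\Omega\le2.
\]
Its frequencies are at most $d_02^m$ in size. The absolute values of its
coefficients have sum at most $2(16/\delta)^{2D}3^{d_0}=e^{o(r)}$. Define
\[
 \widehat{\Psi_v}=\eta^{-2j}\,\overline{G_v}^{\,j}\,\Omega\widehat h,\qquad
 \widehat{F_v}=G_v^j\widehat{\Psi_v},\qquad F=\sum_vF_v .
\]
Then $\Psi_v$ is supported in $[X/2,3X]$, and
\begin{equation}\label{eq:Psi}
 \max_n|\Psi_v(n)|\le e^{o(r)},\qquad
 |\widehat{\Psi_v}|\le2\max(|G_v|,\eta)^{-j}|\widehat h|.
\end{equation}
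Let $J=\sum_nF(n)h(n)=\int_\T\mathcal M\Omega|\widehat h|^2$. The integral to be
estimated is at most $4J$, and $\|F\|^2\le2J$.

\medskip\noindent\emph{Step 3: sieving $|F|^2$.}
Put $v(\ba)=\prod_{i\le r}v(a_i)$ and
\[
 \Theta_v(n;\ba)=\E_{S}\,\Psi_v\Bigl(n-\sum_{i\in S}2^{a_i}\Bigr)
 \prod_{i\notin S}\overline{v(a_i)},
\]
where $S$ runs over the $j$-element subsets of $\{1,\ldots,r\}$. Since
$\E|v|^2=1$, we have $F_v(n)=\E_\ba\,v(\ba)\Theta_v(n;\ba)$. Given
$v,v'\in\mathcal V$, let
\[
 \Phi_y(\ba,\bb)=\Theta_v(y+u;\ba)\overline{v'(\bb)},\qquad
 \Phi'_y(\ba,\bb)=\Theta_{v'}(y+u;\bb)\overline{v(\ba)}.
\]
The term of $\Phi_y$ indexed by $S$ does not depend on the $a_i$ with $i\in S$.
Thus $\Phi_y\in\mathcal H$, and likewise $\Phi'_y\in\mathcal H$. Substituting
$n=y+u$ gives
\begin{equation}\label{eq:lift}
 \sum_n(\nu(n)-\theta^*)F_v(n)\overline{F_{v'}(n)}
 =\sum_{1\le y\le3X}\langle H(y)\Phi_y,\Phi'_y\rangle .
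\end{equation}
Two random sets $S,S'$ share exactly $i$ elements with probability at most
$\binom ji(j/r)^i$. So Parseval's identity and \eqref{eq:Psi} yield
\[
 \sum_y\|\Phi_y\|^2
 =\int_\T|\widehat{\Psi_v}|^2\,\E_{S,S'}|G_v|^{2|S\setminus S'|}
 \le\int_\T|\widehat{\Psi_v}|^2\Bigl(|G_v|^2+\frac jr\Bigr)^j
 \le4\Bigl(1+\frac{jA}K\Bigr)^j\|h\|^2,
\]
and the same final bound holds for $\Phi'_y$. The $y$ with $\|H(y)\|\le\tau$
therefore contribute
\[
 \ll X\bigl(12/\sqrt A+12j\sqrt A/K\bigr)^j\le50^{-j}X
\]
to \eqref{eq:lift}. For each of the other $y$, the norms of $H(y)$, $\Phi_y$
and $\Phi'_y$ are at most $e^{o(r)}$, since $\nu=\nu^*$ on $[1,4X]$. By
\eqref{eq:good} they contribute at most $Xe^{-r+o(r)}$. Summing over at most
$4^j$ pairs $v,v'$ and applying the Cauchy--Schwarz inequality, we get
\[
 J^2\le\|h\|^2\sum_n\nu(n)|F(n)|^2\le\|h\|^2\bigl(4\theta J+O(Xe^{-j})\bigr).
\]
Hence $J\ll\theta\|h\|^2+Xe^{-j/2}$, as required.
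\end{proof}

From now on fix $0<\eps<1/10$, on which implied constants may depend, and put
\[
 \kappa=\eps/1000,\qquad P_1=\exp(L^\eps),\qquad P_2=\exp(L^{1-\eps}).
\]
Let $g$ be the indicator function of the integers $p_1p_2\in(X,2X]$ with
$P_1<p_1\le P_2$. Then $\|g\|^2\asymp X\ell/L$. Let $\Maj$ be the union of the
arcs $|\alpha-b/d|\le P_2/X$ with $d\le P_2$ and $\gcd(b,d)=1$.

\begin{lemma}\label{lem:small}
We have
$\displaystyle\int_{|G|\le L^{-\kappa}}|G\widehat g|^2\ll X\ell^{1.995}/L^2$.
\end{lemma}

\begin{proof}
Put $E_K=\{|G|^2\ge K/m\}$ and $\mathcal I(E)=I(g;E)/\|g\|^2\le1$. It is enough
to show that $\sum_KK\mathcal I(E_K)\ll\ell^{0.995}$, where $K$ runs over the
powers of $2$ in $[1,mL^{-2\kappa}]$. The terms with $K\le\ell^{0.9}$ are
acceptable. The error $XL^{-10}$ in Lemma~\ref{lem:key} is negligible
throughout.

If $K>\ell^{1000}$, split $g$ into $O(\ell)$ parts according to the interval
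$(U,U^2]$ containing $p_1$. Apply Lemma~\ref{lem:key} to each part with
$\mathcal S=\{0\}$, $v=1$, $A=K\ell^{10}$ and $j=\lceil100\ell\log A\rceil$.
Here $Y\le\exp(L^{1-\kappa})<p_2$. We get $K\mathcal I(E_K)\ll\ell^{-5}$, and
there are $O(\ell)$ such $K$.

Only $O(\log\ell)$ values of $K$ remain. For them we shall always have $Y<P_1$,
so that Lemma~\ref{lem:key} applies to $g$ itself. Put
$j_0=\lceil\ell\log^2\ell\rceil$. If $\ell^{2.03}<K\le\ell^{1000}$, take $v=1$,
$A=K^{1.01}$ and $j=j_0$ to get $K\mathcal I(E_K)\ll\ell^{0.99}$.

Suppose now that $\ell^{0.9}<K\le\ell^{2.03}$. Let $z_1=\exp(\log^2\ell)$ and
$z_{i+1}=z_i^2$, and choose $i_0$ with $2^{i_0}\le K^{0.49}<2^{i_0+1}$. For
$1\le i\le i_0$, let $\mathcal P_i$ be the set of primes in $(z_i,z_{i+1}]$
with $\rho(p)\ge p^{1/3}$. At most $z^{2/3}$ odd primes have
$\rho(p)<z^{1/3}$, so
\[
 t_i:=\sum_{p\in\mathcal P_i}\frac1{p-1}=\log2+o(1)>2^{3/4}-1.
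\]
Let $\mathcal S\subset\T$ consist of the fractions whose denominators are
products of distinct primes of $\bigcup_i\mathcal P_i$, at most two from each
$\mathcal P_i$. Its size $D$ satisfies
\[
 \log D\le8K^{0.49}\log^2\ell=o(\ell).
\]
Put $M=\lceil\ell^2\rceil$. Let $B$ be the set of $\alpha$ such that
$\alpha+s\in E_K$ for at least $M$ elements $s\in\mathcal S$.

We first estimate $\mathcal I(B)$. For distinct $s,s'\in\mathcal S$, the
denominator $q\le D^2$ of $s-s'$ has at most four prime factors in each
$\mathcal P_i$. If $p$ is the largest of them, then $q\le p^{12}$ and hence
$\rho(q)\ge q^{1/36}$. By Lemma~\ref{lem:B},
\[
 |G(s-s')|\le z_1^{-c}+D^2/m\le1/(2M).
\]
Thus $v_0(a)=\sum_{i\le M}\zeta_ie(2^as_i)$ satisfies $M/2\le\E|v_0|^2\le2M$
for any distinct $s_i\in\mathcal S$ and any fourth roots of unity $\zeta_i$.
Let $\mathcal V$ be the set of these functions, normalized to have mean square
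$1$. Then $|\mathcal V|\le(4D)^M$, and $\max_v|G_v|^2\ge MK/(4m)$ on $B$. Apply
Lemma~\ref{lem:key} with $MK/4$ in place of $K$, and with $A=K^{1.01}$ and
$j=M\lceil\log(4D)/\log2\rceil$. The conditions \eqref{eq:hyp} hold because
$j\sqrt A\ll MK^{0.995}\log^2\ell$ and $D=L^{o(1)}$. We obtain
\begin{equation}\label{eq:B}
 K\mathcal I(B)\le\ell^{1+o(1)}K^{-0.01}\le\ell^{0.991+o(1)}.
\end{equation}

For $E_K\setminus B$ we use the Selberg weight
\[
 \sigma(n)=\prod_{i\le i_0}\frac1{1+t_i}
 \Bigl(1-\sum_{p\in\mathcal P_i}\frac{c_p(n)}{p-1}\Bigr),
\]
which equals $1$ on the support of $g$. Both $\sigma$ and $\sigma^2$ are linear
combinations of the functions $e(sn)$, $s\in\mathcal S$. Since
$c_p^2=(p-2)c_p+p-1$, the constant coefficient of $\sigma^2$ is
\[
 \vartheta=\prod_{i\le i_0}(1+t_i)^{-1}\ll K^{-0.36},
\]
and every other coefficient has modulus at most $3\vartheta/z_1$. Define $F$ by
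$\widehat F=\widehat g\one_{E_K\setminus B}$. By the definition of $B$,
\[
 \|\sigma F\|^2\le\vartheta\|F\|^2+\frac{3\vartheta}{z_1}\sum_{s\in\mathcal S}
 \int_\T|\widehat F(\alpha)\widehat F(\alpha+s)|\,d\alpha
 \le\vartheta\Bigl(1+\frac{3M}{z_1}\Bigr)\|F\|^2 .
\]
Also $\|F\|^2=\sum_n\sigma(n)F(n)g(n)$, and $\widehat{\sigma F}$ is supported on
$E_K+\mathcal S$. The Cauchy--Schwarz inequality now gives
\[
 \mathcal I(E_K\setminus B)\le2\vartheta\,\mathcal I(E_K+\mathcal S).
\]
If $K\ge\ell^{3/2}$, apply Lemma~\ref{lem:key} to the $D$ functions $e(2^as)$,
with $j=j_0$ and $A=(K/10^3j_0)^2$. It gives
$\mathcal I(E_K+\mathcal S)\le\ell^{3+o(1)}K^{-2}$. So in all cases
\[
 K\mathcal I(E_K\setminus B)\le\ell^{o(1)}K^{0.64}\min(1,\ell^3K^{-2})
 \le\ell^{0.96+o(1)}.
\]
Together with \eqref{eq:B}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $P_1\le P<P'\le\min(P_2,3P/2)$. Let $f$ be the indicator function of the
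integers $p_1p_2$ with $P<p_1\le P'$ and $X/P<p_2\le2X/P$. For any integer
$1\le q\le X/P$, let $\mathfrak N_q$ be the set of $\alpha\notin\Maj$ such that
$q\alpha$ is within $1/P$ of an integer. Then
$I(f;\mathfrak N_q)\ll XP^{-1/11}$.
\end{lemma}

\begin{proof}
By Parseval's identity we may discard the $O(XL/P)$ integers in the support of
$f$ which are not coprime to $q$. Put $T=X/(qP)\ge1$ and
$S(\chi,\beta)=\sum_nf(n)\chi(n)e(n\beta)$ for $\chi$ modulo $q$. Write
$\alpha=b/q+\beta$ with $|\beta|\le T/X$, and let $d$ be the reduced denominator
of $b/q$. Orthogonality gives
\[
 \widehat f(\alpha)=\frac{\mu(d)}{\varphi(d)}S(\chi_0,\beta)+S'(b,\beta),
 \qquad
 \sum_{b\bmod q}|S'(b,\beta)|^2
 =\frac q{\varphi(q)}\sum_{\chi\ne\chi_0}|S(\chi,\beta)|^2.
\]
Let $0\le T_0\le T$. If $T_0/X\le\beta\le T/X$ and $f(n)\ne0$, then
$T_0\le n\beta\le3T$. Inserting this condition and applying Plancherel's
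theorem for the Mellin transform, we get
\begin{equation}\label{eq:mellin}
 \int_{T_0/X}^{T/X}|S(\chi,\beta)|^2d\beta
 \le\int_{\mathbb R}|\mathcal K(t)\mathcal A_1(\chi,t)\mathcal A_2(\chi,t)|^2dt,
\end{equation}
where
\[
 \mathcal K(t)=\int_{T_0}^{3T}e(x)x^{-1/2+it}dx,\qquad
 \mathcal A_i(\chi,t)=\sum_{p_i}\chi(p_i)p_i^{-1/2-it}.
\]
Negative $\beta$ are handled by conjugation. The first and second derivative
tests give $\mathcal K(t)\ll\min(1,T/|t|)$, and also
$\mathcal K(t)\ll T_0^{-1/2}$ if $T_0\ge\max(1,|t|)$. Take $T_0=0$ for
$\chi\ne\chi_0$. For $\chi=\chi_0$ take $T_0=P_2$, provided that $T\ge P_2$. In
both cases \eqref{eq:qrh} implies
\[
 \mathcal K(t)\mathcal A_1(\chi,t)\ll\min(1,T/|t|)P^{9/20}\log^2(q(|t|+2)).
\]
By the mean value theorem \cite[Theorem~6.4]{Mont},
\[
 \sum_{\chi}\int_{|t|\le T'}|\mathcal A_2(\chi,t)|^2dt\ll qT'+X/P
 \qquad(T'\ge1).
\]
So the sum of \eqref{eq:mellin} over $\chi$ is $O(XP^{-1/10}L^4)$. As
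$\sum_{d\mid q}\mu^2(d)/\varphi(d)=q/\varphi(q)\le L$, this disposes of $S'$,
and of the principal term when $|\beta|>P_2/X$. If $|\beta|\le P_2/X$ and
$\alpha\notin\Maj$, then $d>P_2$. The principal term then contributes
\[
 \ll X\sum_{d\mid q,\ d>P_2}\frac{\mu^2(d)}{\varphi(d)}
 \le XP_2^{-1/2}\prod_{p\mid q}\Bigl(1+\frac{\sqrt p}{p-1}\Bigr)
 \le XP_2^{-1/2}e^{O(\sqrt L)}\ll XP^{-1/3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:large}
Let $E=\{|G|>L^{-\kappa}\}$. Then $I(g;E\setminus\Maj)\ll XL^{-10}$.
\end{lemma}

\begin{proof}
Divide $(P_1,P_2]$ into $O(L^{11})$ intervals $(P,P']$ with
$P'\le P(1+L^{-10})$. The sum of the corresponding functions $f$ of
Lemma~\ref{lem:orbit} is an indicator function which differs from $g$ at
$O(XL^{-10})$ integers. So it suffices to prove that
$I(f;E\setminus\Maj)\ll XP^{-1/30}$. Below, $p,p'\in(P,P']$.

Let $N(\alpha)$ count the triples $(p,p',b)$ with $0\le b<p'$ and
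$(p\alpha+b)/p'\in E$. Put $k=\lceil4(\log P)/(\eps\ell)\rceil$ and
$h=\sum_{i\le k}(2^{a_i}-2^{b_i})$, so that $|G(\alpha)|^{2k}=\E\,e(h\alpha)$
and $|h|\le X$. We have $L^{2\kappa k}\le P^{0.01}$. By Lemma~\ref{lem:count},
the probability that $h=0$ is at most $(4k/m)^k\le P^{-2}$.

Choose a Fej\'er kernel $\mathcal F\ge0$ with $\mathcal F\ge1$ on $[0,2]$ and
with Fourier transform supported in $[-1,1]$. Then
\[
 N(\alpha)\le P^{0.01}\sum_{p'}\sum_{n\in\Z}\mathcal F(n/P)
 \sum_{0\le b<p'}\E\,e\Bigl(\frac{h(n\alpha+b)}{p'}\Bigr).
\]
The sum over $b$ forces $p'\mid h$. By Poisson summation, the sum over $n$ is
$O(P)$ and vanishes unless $h\alpha/p'$ is within $1/P$ of an integer. Thus,
for $\alpha\notin\Maj$,
\[
 N(\alpha)\ll P^{1.01}+P^{2.01}\mathcal W(\alpha),\qquad
 \mathcal W=\E\,\one_{h\ne0}\sum_{p'\mid h}\one_{\mathfrak N_{|h|/p'}}.
\]
Lemma~\ref{lem:orbit} gives $\int_\T\mathcal W|\widehat f|^2\ll XLP^{-1/11}$.
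Hence the set where $\mathcal W>P^{-1/20}$ contributes $O(XP^{-1/30})$. On the
remaining part $E'$ of $E\setminus\Maj$ we have $N(\alpha)\ll P^{1.96}$.

Let $\phi=\overline{\widehat f}\,\one_{E'}$ and $Q(\xi)=\sum_{p_2}e(p_2\xi)$, so
that $\widehat f(\alpha)=\sum_pQ(p\alpha)$. Then
\[
 I(f;E')=\int_\T Q(\xi)\sum_p\frac1p\sum_{0\le b<p}
 \phi\Bigl(\frac{\xi+b}p\Bigr)d\xi.
\]
Apply the Cauchy--Schwarz inequality and expand the square. Use
$2|xy|\le|x|^2+|y|^2$ on each nonzero product, and substitute
$\alpha=(\xi+b)/p$. This gives
\[
 I(f;E')^2\ll\frac XP\cdot\frac1P\int_\T|\phi(\alpha)|^2N(\alpha)\,d\alpha
 \ll XP^{-0.04}I(f;E'),
\]
and the lemma follows.
\end{proof}

The last lemma concerns the probability space $\mathcal Z=\prod_p\Z/p\Z$, on
which every function of $n$ with squarefree period is naturally defined. Let
$\E_k$ denote the mean of a periodic function of $k\in\N$. For squarefree $d$,
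put
\[
 \mathfrak a_d(n)=\frac{\mu(d)}{\varphi(d)}\E_k\,c_d(n-2^k),
\]
and put $\mathfrak a_d=0$ otherwise. Then $\Sg_w=\sum_{d\mid W}\mathfrak a_d$.

\begin{lemma}\label{lem:local}
The series $\Sg=\sum_d\mathfrak a_d$ converges in $L^2(\mathcal Z)$ in any
order. Up to a null set, $\{\Sg>0\}$ equals
$\mathcal U=\bigcap_w\{\Sg_w>0\}$.
\end{lemma}

\begin{proof}
The $\mathfrak a_d$ are orthogonal, with mean squares at most
$\mu^2(d)d/(\varphi(d)^2\rho(d))$. So the first assertion follows from
\eqref{eq:conv}. It implies that $\Sg=0$ almost everywhere outside
$\mathcal U$.

For $i\ge3$, put $J=i!$ and let $W_i$ be the product of the primes dividing
$2(2^J-1)$. These include all $p\le i$. Consider a class modulo $W_i$ which
meets $\mathcal U$. There is $k_0$ such that, on this class, $n-2^k$ is coprime
to $W_i$ for all positive $k\equiv k_0\pmod J$. Hence $\Sg_w\ge Y_w/J$ on the
class, where
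\[
 Y_w(n)=\E_{k\equiv k_0\,(J)}\prod_{p\le w,\ p\nmid W_i}
 \frac p{p-1}\one_{p\nmid n-2^k}.
\]
Let $\rho_J(d)$ be the order of $2^J$ modulo $d$. On our class $Y_w$ has mean
$1$, and its mean square is at most
\[
 \E_{k,k'\equiv k_0\,(J)}
 \prod_{\substack{p\le w,\ p\nmid W_i\\p\mid2^k-2^{k'}}}\Bigl(1+\frac1{p-1}\Bigr)
 \le\sum_{\gcd(d,W_i)=1}\frac{\mu^2(d)}{\varphi(d)\rho_J(d)}.
\]
If $\rho_J(d)\le t$, then $d\mid2^{J\cdot t!}-1$. By Lemma~\ref{lem:E} and
Mertens' theorem, the sum of $\mu^2(d)/\varphi(d)$ over such $d$ coprime to
$W_i$ is
\[
 \ll\frac{\log\log(i!\,t!)}{\log i}\ll\log(2t).
\]
So the mean square of $Y_w$ is at most an absolute constant $C$, and
$Y_w\ge1/2$ on a proportion at least $1/(4C)$ of the class. Letting
$w\to\infty$, we see that the conditional probability of $\Sg>0$, given $n$
modulo $W_i$, is at least $1/(4C)$ at every point of $\mathcal U$. By L\'evy's
zero--one law, this conditional probability tends to $\one_{\Sg>0}$ almost
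everywhere as $i\to\infty$. Hence $\Sg>0$ almost everywhere on $\mathcal U$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Let $\alpha=b/d+\beta\in\Maj$ and $d_p=d/\gcd(d,p)$. By \eqref{eq:qrh} with
$t=0$ and partial summation in $p_2$,
\begin{equation}\label{eq:major}
 \widehat g(\alpha)=\sum_{P_1<p\le P_2}\frac{\mu(d_p)}{p\,\varphi(d_p)}
 \int_X^{2X}\frac{e(\beta x)}{\log(x/p)}\,dx+O(X^{0.96}).
\end{equation}
The main term vanishes if $4\mid d$, and it is always
\[
 \ll\frac{\ell+\omega(d)}{\varphi(d)}\cdot\frac{X}{L(1+X|\beta|)}.
\]
Orthogonality gives $\sum_{b\bmod d}|G(b/d+\beta)|^2\le d/\rho(d)+d/m$. Fix
$w,V\ge2$, and let $\Maj_0$ be the part of $\Maj$ with $d\le w$ and
$|\beta|\le V/X$. It follows that
\[
 \frac{L^2}{X\ell^2}\int_{\Maj\setminus\Maj_0}|G\widehat g|^2
 \ll\sum_{\substack{d\le P_2\\4\nmid d}}\frac{(1+\omega(d))^2d}{\varphi(d)^2}
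 \Bigl(\frac{\one_{d>w}+1/V}{\rho(d)}+\frac1m\Bigr)+o(1).
\]
The terms with $1/m$ contribute $O(\ell^4L^{-\eps})=o(1)$. By \eqref{eq:conv},
the others contribute $O(\delta_w+1/V)$, where $\delta_w\to0$ as $w\to\infty$.

Put $\lambda=\sum_{P_1<p\le P_2}1/p=(1-2\eps)\ell+o(1)$ and
\[
 g^\sharp(n)=\frac\lambda L\one_{X<n\le2X}\sum_{d\le w}
 \frac{\mu(d)}{\varphi(d)}c_d(n).
\]
By \eqref{eq:major}, $\widehat g-\widehat{g^\sharp}=o(X\ell/L)$ on $\Maj_0$.
Summing geometric series gives
$I(g^\sharp;\T\setminus\Maj_0)\ll_wX\ell^2/(L^2V)$. Lemmas~\ref{lem:small}
and~\ref{lem:large} show that
$\int_{\T\setminus\Maj}|G\widehat g|^2=o(X\ell^2/L^2)$. Letting first $X$ and
then $V$ tend to infinity, we conclude that
\begin{equation}\label{eq:variance}
 \limsup_{X\to\infty}\frac{L^2}{X\ell^2}
 \int_\T|G|^2|\widehat g-\widehat{g^\sharp}|^2\ll\delta_w.
\end{equation}
Let $R_0(n)=\sum_{a\le m}g(n-2^a)$, so that $R_0\le R$ and
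$\widehat{R_0}=mG\widehat g$. For $X+2^m<n\le2X$ we have
\[
 \frac{\log2}\lambda\sum_{a\le m}g^\sharp(n-2^a)
 =\sum_{d\le w}\mathfrak a_d(n)+o(1),
\]
and for the other $o(X)$ integers of $(X,2X]$ the left side is $O_w(1)$. By
Lemma~\ref{lem:local}, the mean square of $\Sg_w-\sum_{d\le w}\mathfrak a_d$
tends to zero as $w\to\infty$. So \eqref{eq:variance} and Parseval's identity
give
\begin{equation}\label{eq:L2}
 \lim_{w\to\infty}\limsup_{X\to\infty}\frac1X\sum_{X<n\le2X}
 \Bigl|\frac{R_0(n)\log2}{\lambda}-\Sg_w(n)\Bigr|^2=0.
\end{equation}
By Landau's asymptotic formula for the number of products of two primes and by
the prime number theorem,
\[
 \sum_{X<n\le2X}R(n)\sim\frac{X\ell}{\log2},\qquad
 \sum_{X<n\le2X}R_0(n)\sim\frac{(1-2\eps)X\ell}{\log2}.
\]
Hence the mean of $|R/\ell-R_0/\lambda|\log2$ over $(X,2X]$ is at most
$4\eps+o(1)$. As $\eps$ is arbitrary, \eqref{eq:L2} proves the theorem with the
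sum restricted to a dyadic interval. Summing over dyadic intervals finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:local}, the set $\{\Sg>0\}$ has measure $\Delta$. Given
$\delta>0$, choose $c>0$ such that $\{\Sg>3c\}$ has measure greater than
$\Delta-\delta$. For all large $w$, the set $\{n:0<\Sg_w(n)<2c\}$ then has
density less than $2\delta$. By Theorem~\ref{thm:asym}, for all large $w$ the
set of $n$ with
\[
 \Bigl|\frac{R(n)\log2}{\log\log n}-\Sg_w(n)\Bigr|>c
\]
has upper density less than $\delta$. Thus $R(n)\ge c\log\log n$ for all $n$
with $\Sg_w(n)>0$, apart from a set of upper density at most $3\delta$. Every
$n$ which is not covered has $\Sg_w(n)>0$, and $\delta$ is arbitrary. So
$R(n)\ge\psi(n)$ for almost all such $n$, and $\{n:R(n)\ge\psi(n)\}$ has lower
density at least $\Delta$.

If $\Sg_w(n)=0$, then every representation of $n$ uses a prime $p_1\le w$.
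Therefore
\begin{equation}\label{eq:covered}
 \sum_{n\le x,\ \Sg_w(n)=0}R(n)\le\frac{\log x}{\log2}\sum_{p\le w}\pi(x/p)\ll_wx.
\end{equation}
So $R(n)<\psi(n)$ for almost all $n$ with $\Sg_w(n)=0$. Letting $w\to\infty$,
we see that $\{n:R(n)\ge\psi(n)\}$ has upper density at most $\Delta$.

The progression of Erd\H{o}s~\cite{Erdos50} shows that $\Delta<1/2$. Finally,
$\Sg$ has mean $1$. Computing the mean square of $\Sg_w$ prime by prime and
letting $w\to\infty$, we find that $\Sg$ has mean square
\[
 2\prod_{p>2}\Bigl(1-\frac1{(p-1)^2}\Bigr)
 \sum_{2\nmid d}\frac{\mu^2(d)}{\rho(d)\prod_{p\mid d}(p-2)}<2\cdot1.279,
\]
where the numerical bound is that of Platt and Trudgian~\cite[p.~55]{PT}. By
the Cauchy--Schwarz inequality, $\Delta>1/2.558>0.39$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If the progression contains no covered integer, apply Theorem~\ref{thm:main}.
Otherwise it contains an infinite subprogression on which some $\Sg_w$
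vanishes. By \eqref{eq:covered}, $R$ has bounded mean there. So for large $t$ a
positive proportion of the terms have $R(n)<t$.
\end{proof}

\end{document}
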